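\documentclass[11pt,a4paper]{amsart}
\usepackage{fullpage,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thmi}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\eps}{\varepsilon}
\newcommand{\CAT}{\operatorname{CAT}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\supp}{\operatorname{supp}}

\title[Ping-pong with bounded multiplicity]{Ping-pong with bounded multiplicity for \\ groups acting on $\CAT(0)$ spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\parindent 0cm
\parskip 2mm

\begin{abstract}
We show that a finitely generated group acting properly on a $\CAT(0)$ space of bounded geometry is either elementary amenable or contains exponentially large sets which play ping-pong with bounded multiplicity. Multiplicity one would be the Tits Alternative. The main step is a theorem on uniform escape of random walks, valid in every proper $\CAT(0)$ space, which we prove using harmonic maps on weighted trees.
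\end{abstract}

\maketitle

\section{Introduction}

Tits showed that a finitely generated linear group is virtually solvable or has a nonabelian free subgroup~\cite{Tits}, and it is a long-standing problem whether groups acting on $\CAT(0)$ spaces obey a similar alternative. The fixed point theorem of Schillewaert, Struyve and Thomas for affine buildings of types $\tilde A_2$ and $\tilde C_2$~\cite{SST} arose from a test case for this problem. We establish a weak form of the alternative which holds in all dimensions, and which needs neither a cell structure nor a cocompact action.

Let $G$ be a group and let $A=A^{-1}$ be a finite subset of $G\setminus\{1\}$. We say that $A$ \emph{plays ping-pong with multiplicity $K$} if there is a function $h:G\to\R$ such that, for every $g\in G$,
\[
h(ga)>h(g)\quad\text{for all but at most $K$ elements $a\in A$.}
\]
Looking at a maximum of $h$, we see that every finite subgraph of the Cayley graph of $(G,A)$ then has a vertex of degree at most $K$. So for $K=1$ this Cayley graph is a forest, and $G$ has a nonabelian free subgroup as soon as $|A|\geq 3$. Conversely, a basis of a free subgroup, together with its inverses, plays ping-pong with multiplicity $1$.

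A metric space has \emph{bounded geometry} if, for all $r>\eps>0$, there is a uniform bound on the size of an $\eps$-separated subset of a ball of radius $r$. Examples include all proper cocompact spaces, and all Hadamard manifolds with curvature bounded below.

\begin{thmi}\label{thm:main}
Let $G$ be a finitely generated group acting properly by isometries on a complete $\CAT(0)$ space of bounded geometry. Then either $G$ is elementary amenable, or there are $K\geq 1$ and $\delta>0$ such that, for all large $n$, the word ball of radius $n$ in $G$ contains a set of at least $e^{\delta n}$ elements which plays ping-pong with multiplicity $K$.
\end{thmi}

\begin{rmk}
Theorem~\ref{thm:main} falls short of the Tits Alternative, which is the same statement with $K=1$. Our constant $K$ is independent of $n$ but depends on the action, and we do not obtain a free subgroup in general.
\end{rmk}

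Amenable subgroups of $\CAT(0)$ groups are virtually abelian~\cite{AB}, which gives the following special case.

\begin{corollary}\label{cor:cat0}
Let $\Gamma$ act properly and cocompactly on a proper $\CAT(0)$ space. Then every finitely generated subgroup of $\Gamma$ is virtually abelian or satisfies the second alternative of Theorem~\ref{thm:main}.
\end{corollary}

For some purposes bounded multiplicity is as good as freeness. A group is \emph{unitarisable} if each of its uniformly bounded representations on a Hilbert space is similar to a unitary one. Amenable groups are unitarisable, and Dixmier asked whether the converse holds; see~\cite{Pisier}.

\begin{corollary}\label{cor:dixmier}
A group acting properly by isometries on a complete $\CAT(0)$ space of bounded geometry is unitarisable if and only if it is amenable.
\end{corollary}

The geometric content of Theorem~\ref{thm:main} lies in the next result, where we assume neither bounded geometry nor properness of the action. Let $\mu$ be a symmetric probability measure on $G$ whose support is finite and generates $G$. Put $Z_n=s_1\cdots s_n$, where the $s_i$ are independent with law $\mu$. We count a point as a flat.

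\begin{thmi}\label{thm:escape}
Let $G$ be a finitely generated group acting by isometries on a proper $\CAT(0)$ space $X$. Suppose that $G$ fixes no point of $\partial X$ and preserves no flat. Then $G$ preserves a closed convex subset $\R^l\times Y$ together with its splitting, where $l\geq 0$ and the following holds. For each $x\in Y$ there are $\lambda,c,C>0$ such that
\begin{equation}\label{eq:escape}
\PP\big(\,d(y,Z_nx)\leq d(y,x)+\lambda n\,\big)\leq Ce^{-cn}\qquad\text{for all $y\in Y$ and $n\geq 1$.}
\end{equation}
\end{thmi}

The essential feature of~\eqref{eq:escape} is that the constants do not depend on $y$. The Euclidean factor has to be removed, since a symmetric random walk has no drift there. Passing to a convex subset is also necessary, as one sees by multiplying $X$ by a line on which $G$ acts through a reflection.

The Tits Alternative itself is known for several classes of spaces. When there is a bound on the orders of finite subgroups, it was proved for proper actions on finite-dimensional $\CAT(0)$ cube complexes by Sageev and Wise~\cite{SW}, and on $2$-dimensional $\CAT(0)$ complexes by Osajda and Przytycki~\cite{OP}. Cavallucci, Lytchak and Stadler recently proved rank rigidity for geometric actions on geodesically complete spaces~\cite{CLS}; this concerns a cocompact group rather than its arbitrary subgroups. Fixed point theorems in the spirit of~\cite{SST} were obtained by Norin, Osajda and Przytycki~\cite{NOP} and by Schillewaert~\cite{Sch}. Hou, Izeki, Ji, Karlsson and Wu~\cite{HIJKW} showed that torsion subgroups of $\CAT(0)$ groups are finite, and that a group as in Theorem~\ref{thm:main} is finite if it has bounded exponent.

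The closest predecessor of Theorem~\ref{thm:escape} is due to Izeki. We state it in our setting.

\begin{thm}[Theorem A of~\cite{Izeki}]\label{thm:izeki}
Let $G$ be a finitely generated group acting by isometries on a proper $\CAT(0)$ space $X$. If $\frac1n\E\, d(x,Z_nx)\to 0$, then $G$ fixes a point of $\partial X$ or preserves a flat.
\end{thm}

\begin{rmk}
Theorem~\ref{thm:izeki} says that a non-elementary random walk escapes from its starting point, and it corresponds to the case $y=x$ of~\eqref{eq:escape}. It leaves room for a point at infinity which is orthogonal to all the directions of escape. Such a point would defeat any attempt at ping-pong with the distance function, and Theorem~\ref{thm:escape} shows that $\partial Y$ contains none. We take from~\cite{Izeki} the idea that Busemann functions become subharmonic when composed with an equivariant harmonic map. Our new ingredient is a family of harmonic maps which reach every iterated midpoint of an orbit.
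\end{rmk}

We prove both theorems in Section~\ref{sec:proof}. After reducing to a minimal action on a space $Y$ with no Euclidean factor, we attach weighted binary trees to random tuples of orbit points, and choose the orbit so as to minimise the expected energy. The lemmas of Section~\ref{sec:local} then show that a stationary measure with nonpositive drift is supported on points whose Busemann functions are affine on all of $Y$. An argument going back to Adams and Ballmann~\cite{AB} excludes this (see Proposition~\ref{prop:drift}), and Theorem~\ref{thm:escape} follows by the compactness method of Furstenberg and Kifer~\cite{FK}.

For Theorem~\ref{thm:main} we choose the ping-pong set at random, and play the exponential estimate~\eqref{eq:escape} against the exponential growth of balls. The sets obtained are analogues of the Schottky sets used for Gromov hyperbolic spaces, for instance in~\cite{Gouezel}. Fixed points at infinity are removed by taking limits along rays, as in~\cite[Section 2]{HIJKW}.

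Our reference for $\CAT(0)$ spaces and ultralimits is Bridson--Haefliger~\cite{BH}.

\section{Local lemmas}\label{sec:local}

Let $X$ be a proper $\CAT(0)$ space with base point $x$. No random walk appears in this section. For $y\in X$ put $b_y(z)=d(y,z)-d(y,x)$, and for $y\in\partial X$ let $b_y$ be the Busemann function of $y$ which vanishes at $x$. Each $b_y$ is convex and $1$-Lipschitz, and $b_y(z)$ depends continuously on $y$ in the compact metrisable space $\overline X=X\cup\partial X$ \cite[Chapter II.8]{BH}. For an isometry $g$ we have
\begin{equation}\label{eq:cocycle}
b_y(g^{-1}z)=b_y(g^{-1}x)+b_{gy}(z).
\end{equation}
A function is \emph{affine} if its restriction to each geodesic is affine.

We will use Jensen's inequality~\cite[Theorem 6.2]{Sturm}. If $\pi$ is a probability measure on $X$ with finite second moment, and $z$ is its \emph{barycentre}, that is, the minimiser of $u\mapsto\int d(u,v)^2\,d\pi(v)$, then $b(z)\leq\int b\,d\pi$ for every convex Lipschitz function $b$.

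Fix $k\geq 2$ and $0<\eps<1$. Let $T$ be the complete rooted binary tree with $N=2^k$ leaves, numbered $1,\dots,N$. The leaves have height $0$, and an edge $vw$ between heights $j$ and $j+1$ has weight $\omega_{vw}=\eps^j$. Write $i'$ for the parent of the leaf $i$. The \emph{energy} of a map $\varphi$ from the vertices of $T$ to $X$ is
\[
\sum_{vw}\omega_{vw}\,d(\varphi(v),\varphi(w))^2 .
\]
A \emph{filling} of $\bu=(u_1,\dots,u_N)\in X^N$ is a map of least energy among those sending each leaf $i$ to $u_i$. Fillings exist since $X$ is proper. We denote their energy by $e_\eps(\bu)$. By Minkowski's inequality, $\sqrt{e_\eps}$ is Lipschitz on $X^N$. The \emph{top segment} of a filling is the geodesic joining the images of the two children of the root.

\begin{lemma}\label{lem:filling}
There is a stochastic matrix $(P_{ij})$ with positive entries, depending only on $k$ and $\eps$, such that for every filling $\varphi$ of a tuple $\bu$, every convex Lipschitz function $b$ and every leaf $i$,
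\[
b(\varphi(i'))\leq\sum_{j=1}^N P_{ij}\,b(u_j).
\]
If equality holds for some $i$, then $b$ is affine on the top segment of $\varphi$.
\end{lemma}

\begin{proof}
By minimality, the image of each inner vertex is the weighted barycentre of the images of its neighbours. So by Jensen's inequality $b\circ\varphi$ is subharmonic at the inner vertices, for the random walk on $T$ defined by the weights. Let $f$ be the function which is harmonic at the inner vertices and equal to $b\circ\varphi$ on the leaves. Then $f(i')=\sum_jP_{ij}b(u_j)$, where $P_{ij}>0$ is the probability that $j$ is the first leaf visited by the walk started at $i'$. The maximum principle gives $b\circ\varphi\leq f$.

The inner vertices span a connected subtree, so if $b\circ\varphi-f$ vanishes at one of them, it vanishes everywhere. In that case $b\circ\varphi$ is harmonic at the root, whose image is the midpoint of the top segment. A convex function on a segment is affine if its value at the midpoint is the mean of its values at the ends.
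\end{proof}

\begin{lemma}\label{lem:midpoints}
Let $\eps_n\to0$ and $\bu_n\to\bu$, and let $\varphi_n$ be a filling of $\bu_n$ for the parameter $\eps_n$. Then $\varphi_n$ converges to the map which sends each leaf $i$ to $u_i$, and each inner vertex to the midpoint of the images of its children.
\end{lemma}

\begin{proof}
The maximum principle, applied to $b=d(x,\cdot)$, shows that the $\varphi_n$ take values in a fixed ball. Let $\varphi$ be any subsequential limit. If $v$ has children $v_1,v_2$ and parent $w$, then $\varphi_n(v)$ minimises
\[
d(\cdot,\varphi_n(v_1))^2+d(\cdot,\varphi_n(v_2))^2+\eps_n\,d(\cdot,\varphi_n(w))^2 .
\]
At the root the last term is absent. Hence $\varphi(v)$ minimises $d(\cdot,\varphi(v_1))^2+d(\cdot,\varphi(v_2))^2$, so it is the required midpoint. This determines $\varphi$.
\end{proof}

We now turn to affine Busemann functions. The next two lemmas are essentially due to Adams and Ballmann~\cite[Section 1]{AB}, and we include proofs of the versions we need. For $\xi\in\partial X$ and $t\geq0$, let $\Phi^\xi_t(w)$ be the point at distance $t$ from $w$ on the ray $[w,\xi)$.

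\begin{lemma}\label{lem:strip}
If $b_\xi$ is affine, then for all $z,w\in X$ and $t\geq0$,
\[
d(z,\Phi^\xi_t w)^2=d(z,w)^2+t^2+2t\,(b_\xi(z)-b_\xi(w)).
\]
Moreover $\Phi^\xi_t$ is an isometric embedding.
\end{lemma}

\begin{proof}
We may assume $z\neq w$. The function $f(t)=d(z,\Phi^\xi_tw)^2-t^2$ is convex by the $\CAT(0)$ inequality, and $f(t)/t\to2(b_\xi(z)-b_\xi(w))$ as $t\to\infty$. By the first variation formula~\cite[Corollary II.3.6]{BH}, its initial slope is $-2d(z,w)\cos\theta$, where $\theta=\angle_w(z,\xi)$.

Now $b_\xi-b_\xi(w)\leq d(\cdot,\Phi_1^\xi w)-1$, with equality at $w$. So the initial slope of $b_\xi$ along $[w,z]$ is at most $-\cos\theta$. As $b_\xi$ is affine, this gives $b_\xi(z)-b_\xi(w)\leq-d(z,w)\cos\theta$. Thus the asymptotic slope of $f$ is at most its initial slope, and $f$ is affine. This proves the formula. Applying it twice gives $d(\Phi^\xi_tz,\Phi^\xi_tw)=d(z,w)$.
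\end{proof}

Recall that a \emph{Clifford translation} is an isometry which moves all points the same distance.

\begin{lemma}\label{lem:flat}
If $b_\xi$ is affine for some $\xi\in\partial X$, then $\Isom(X)$ fixes a point of $\partial X$ or $X$ has a nontrivial Clifford translation.
\end{lemma}

\begin{proof}
The set $F$ of all such $\xi$ is compact and invariant under $\Isom(X)$. For $\xi,\eta\in F$, the affine function $b_\eta$ has the same slope along all rays to $\xi$. Call this slope $-\kappa(\xi,\eta)$. Then $\kappa$ is continuous and $\kappa(\xi,\xi)=1$. Also $\kappa$ is symmetric, because $d(\Phi^\xi_1x,\Phi^\eta_1x)^2=2-2\kappa(\xi,\eta)$ by Lemma~\ref{lem:strip}.

For a signed measure $m$ on $F$ put $Q(m)=\iint\kappa\,dm\,dm$. For a finitely supported positive measure $a=\sum t_i\delta_{\xi_i}$, let $\Phi_a$ be the composition of the maps $\Phi^{\xi_i}_{t_i}$, in any order. Lemma~\ref{lem:strip} and induction give
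\begin{equation}\label{eq:Q}
d(z,\Phi_az)^2=Q(a)\qquad\text{for all $z\in X$.}
\end{equation}
So the minimum $q$ of $Q$ over all probability measures on $F$ is nonnegative. Let $m$ be a minimiser. Comparing $m$ with $(1-s)m+s\delta_\eta$ for small $s>0$, we find that $\int\kappa(\eta,\cdot)\,dm\geq q$ for all $\eta\in F$.

\emph{Case I: $q>0$.} Choose a finitely supported probability measure $a$ with $\int\kappa(\eta,\cdot)\,da\geq q/2$ for all $\eta\in F$. The points $z_n=\Phi_a^nx$ satisfy $d(x,z_n)\leq n$ and $b_\eta(z_n)\leq-nq/2$. So the segments $[x,z_n]$ subconverge to a ray $r$ with $b_\eta(r(t))\leq-tq/2$ for all $\eta\in F$. By Lemma~\ref{lem:strip},
\[
d(r(t),\Phi^\eta_tx)^2\leq(2-q)t^2 .
\]
It follows from~\cite[Proposition II.9.8]{BH} that $F$ lies in an angular ball of radius less than $\pi/2$ about $r(\infty)$. Since $(\partial X,\angle)$ is a complete $\CAT(1)$ space, $F$ has a unique circumcentre~\cite[Theorem II.9.13 and Proposition II.2.7]{BH}. This point is fixed by $\Isom(X)$.

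\emph{Case II: $q=0$.} The continuous function $\eta\mapsto\int\kappa(\eta,\cdot)\,dm$ is nonnegative with $m$-integral zero, so it vanishes on $\supp m$. Let $\xi\in\supp m$, let $U$ be an open neighbourhood of $\xi$, and let $m_U$ be the normalised restriction of $m$ to $U$. Then
\[
Q\Big(\delta_\xi+\frac{m|_{F\setminus U}}{m(U)}\Big)=Q\Big(\delta_\xi-m_U+\frac{m}{m(U)}\Big)=Q(\delta_\xi-m_U),
\]
which tends to $0$ as $U$ shrinks. Hence there are finitely supported positive measures $a$ with $Q(\delta_\xi+a)$ arbitrarily small. By~\eqref{eq:Q}, each $z\in X$ is then a limit of points $\Phi_1^\xi\Phi_az$. So the isometric embedding $\Phi_1^\xi$ has dense image, and is therefore onto. It moves every point by distance $1$.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

In Sections~\ref{sec:reductions}--\ref{sec:escape} we assume the hypotheses of Theorem~\ref{thm:escape} and prove that theorem. We deduce Theorem~\ref{thm:main} and Corollary~\ref{cor:dixmier} in Sections~\ref{sec:pingpong} and~\ref{sec:end}.

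\subsection{Reductions}\label{sec:reductions}

Put $\hat\mu=\sum_{n\geq0}2^{-n-1}\mu^{*n}$. This is the law of the walk stopped at an independent random time of mean $1$. It is symmetric, has support $G$, and has finite second moment. Define
\[
D(z)=\sum_{g,g'\in G}\hat\mu(g)\hat\mu(g')\,d(gz,g'z)^2 .
\]

\begin{lemma}\label{lem:proper}
The sublevel sets of $D$ are compact.
\end{lemma}

\begin{proof}
They are closed and convex. An unbounded one would contain a ray. Every element of $G$ would have bounded displacement along this ray, and so would fix its endpoint.
\end{proof}

An action is \emph{minimal} if there is no proper nonempty closed convex invariant subset.

\begin{lemma}\label{lem:minimal}
The group $G$ preserves a closed convex subset $\R^l\times Y$ of $X$ and its splitting, where $Y$ is not a point and has no nontrivial Clifford translation. The action on $Y$ is minimal and has no fixed point in $\partial Y$.
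\end{lemma}

\begin{proof}
Projection onto a closed convex invariant subset does not increase $D$. Hence all such nonempty subsets meet one fixed sublevel set of $D$, and by Lemma~\ref{lem:proper} and Zorn's lemma there is a minimal one. By~\cite[Theorem II.6.15]{BH} it splits as $\R^l\times Y$, where $Y$ has no nontrivial Clifford translation and all isometries preserve the splitting. The action on $Y$ is again minimal, and a fixed point in $\partial Y$ would be a fixed point in $\partial X$. Finally, $Y$ is not a point since $G$ preserves no flat.
\end{proof}

From now on we work in $Y$, with an arbitrary base point $x$. The functions $D$ and $b_y$ are taken in $Y$, and Lemma~\ref{lem:proper} applies to this space as well.

\subsection{Constructions}\label{sec:constructions}

Fix $k\geq2$ and $0<\eps<1$, and put $N=2^k$. Let $\bg=(g_1,\dots,g_N)$ have independent entries of law $\hat\mu$, and define
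\[
\mathcal E_\eps(z)=\E\,e_\eps(g_1z,\dots,g_Nz),\qquad z\in Y.
\]

\begin{lemma}\label{lem:minimiser}
The function $\mathcal E_\eps$ attains its minimum at some point $z_{k,\eps}$. For fixed $k$ we have $\limsup_{\eps\to0}D(z_{k,\eps})\leq D(x)$.
\end{lemma}

\begin{proof}
The two edges below a vertex of height $1$ contribute at least half the squared distance between the images of its children. There are $N/2$ such vertices, so $\mathcal E_\eps\geq\frac N4D$. As $\mathcal E_\eps$ is lower semicontinuous by Fatou's lemma, Lemma~\ref{lem:proper} gives a minimiser.

For the tuple $(g_1x,\dots,g_Nx)$, send each vertex of height $1$ to the midpoint of the images of its children, and all higher vertices to $x$. This shows that $\mathcal E_\eps(x)\leq\frac N4D(x)+\eps C_k$ for some finite $C_k$ independent of $\eps$. The second claim follows.
\end{proof}

Write $z=z_{k,\eps}$, and for each $\bg\in G^N$ choose a filling $\varphi_\bg$ of $(g_1z,\dots,g_Nz)$.

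\begin{lemma}\label{lem:chain}
For every convex Lipschitz function $b$ on $Y$,
\[
b(z)\ \leq\ \frac1N\sum_{i}\E\,b\big(g_i^{-1}\varphi_\bg(i')\big)\ \leq\ \frac1N\sum_{i,j}P_{ij}\,\E\,b(g_i^{-1}g_jz).
\]
If the second inequality is an equality, then for every $\bg\in G^N$ the function $b\circ g_1^{-1}$ is affine on the top segment of $\varphi_\bg$.
\end{lemma}

\begin{proof}
Given $u\in Y$, modify each $\varphi_\bg$ by moving the image of every leaf $i$ to $g_iu$, keeping the inner vertices in place. The expected energy of the modified maps is
\[
\sum_i\E\,d\big(u,g_i^{-1}\varphi_\bg(i')\big)^2+\text{constant}.
\]
This quantity is at least $\mathcal E_\eps(u)\geq\mathcal E_\eps(z)$, and it equals $\mathcal E_\eps(z)$ when $u=z$. So $z$ is the barycentre of the random point $g_i^{-1}\varphi_\bg(i')$, where $i$ is chosen uniformly. The first inequality is now Jensen's.

The second follows by averaging the inequalities of Lemma~\ref{lem:filling} for the convex functions $b\circ g_i^{-1}$. Every $\bg$ has positive probability, so equality on average forces equality for each $\bg$ and $i$. The last claim then follows from Lemma~\ref{lem:filling}.
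\end{proof}

\subsection{Drift of Busemann functions}\label{sec:drift}

A probability measure $\nu$ on $\overline Y$ is \emph{stationary} if $\sum_g\mu(g)\,g_*\nu=\nu$. Its support is then $G$-invariant. We define its \emph{drift} by
\[
\beta(\nu)=\int\sum_g\mu(g)\,b_y(g^{-1}x)\,d\nu(y).
\]
By~\eqref{eq:cocycle} and stationarity, the function $f(z)=\int b_y(z)\,d\nu(y)$ satisfies $\sum_g\mu(g)f(g^{-1}z)=f(z)+\beta(\nu)$. Iterating, and using the symmetry of $\mu$, we obtain
\begin{equation}\label{eq:drift}
\int\E\,\big[b_y(Z_nz)-b_y(z)\big]\,d\nu(y)=n\beta(\nu)\qquad\text{for all $z\in Y$ and $n\geq0$.}
\end{equation}
It is important that the right-hand side does not depend on $z$, since we will vary this point.

\begin{prop}\label{prop:drift}
Every stationary measure on $\overline Y$ has strictly positive drift.
\end{prop}

\begin{proof}
Suppose that $\beta(\nu)\leq0$. We will show that $b_y$ is affine on $Y$ for each $y\in\supp\nu$.

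Fix $k$ and $\eps$, and let $z$ and $\varphi_\bg$ be as in Section~\ref{sec:constructions}. For $i\neq j$, the element $g_i^{-1}g_j$ has the law of the walk stopped at an independent time of mean $2$. So~\eqref{eq:drift} gives
\[
\int\Big(\frac1N\sum_{i,j}P_{ij}\,\E\,b_y(g_i^{-1}g_jz)-b_y(z)\Big)d\nu(y)=\frac{2\beta(\nu)}N\sum_{i\neq j}P_{ij}\leq0 .
\]
Hence both inequalities in Lemma~\ref{lem:chain} are equalities for $b=b_y$, for $\nu$-almost every $y$. Thus $b_y\circ g_1^{-1}$ is affine on the top segment of $\varphi_\bg$, for all $\bg$ and almost all $y$. By continuity this holds for all $y\in\supp\nu$. Now $b_y\circ g_1^{-1}$ differs from $b_{g_1y}$ by a constant, and $\supp\nu$ is invariant. We conclude that
\begin{equation}\label{eq:top}
\text{$b_y$ is affine on the top segment of $\varphi_\bg$, for all $y\in\supp\nu$ and $\bg\in G^N$.}
\end{equation}

Fix $y\in\supp\nu$. For $u\in Y$ let $M_0(u)=Gu$, and let $M_{j+1}(u)$ be the set of midpoints of pairs of points of $M_j(u)$. We allow the two points to coincide, so these sets increase with $j$.

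By Lemmas~\ref{lem:proper} and~\ref{lem:minimiser}, as $\eps\to0$ the points $z_{k,\eps}$ subconverge to a point $z_k$ with $D(z_k)\leq D(x)$. By~\eqref{eq:top} and Lemma~\ref{lem:midpoints}, the function $b_y$ is affine on every segment with endpoints in $M_{k-1}(z_k)$. The points $z_k$ in turn subconverge to a point $z_\infty$. An iterated midpoint of given translates of $u$ depends continuously on $u$, so $b_y$ is affine on every segment with endpoints in $M=\bigcup_jM_j(z_\infty)$. The set $M$ is $G$-invariant and closed under taking midpoints. Its closure is therefore convex, and equals $Y$ by minimality. Hence $b_y$ is affine on $Y$.

If $y\in\partial Y$, this contradicts Lemmas~\ref{lem:flat} and~\ref{lem:minimal}. If $y\in Y$, then no two distinct points are at the same distance from $y$, since their midpoint would be strictly closer. So $Y$ is a segment or a ray, and $G$ fixes a point of $Y$. This again contradicts Lemma~\ref{lem:minimal}.
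\end{proof}

\subsection{End of proof of Theorem~\ref{thm:escape}}\label{sec:escape}

\begin{lemma}\label{lem:uniform}
There are $p\geq1$ and $\lambda>0$ such that $\E\,b_y(Z_px)\geq2\lambda p$ for all $y\in\overline Y$.
\end{lemma}

\begin{proof}
If not, then by compactness there is for each $n$ a point $y_n\in\overline Y$ with $\E\,b_{y_n}(Z_nx)\leq0$. Put $\nu_n=\frac1n\sum_{j=0}^{n-1}\mu^{*j}*\delta_{y_n}$. By~\eqref{eq:cocycle} and the symmetry of $\mu$,
\[
\int\sum_g\mu(g)\,b_y(g^{-1}x)\,d\nu_n(y)=\frac1n\,\E\,b_{y_n}(Z_nx)\leq0 .
\]
Any weak limit point of the $\nu_n$ is then stationary with nonpositive drift, contrary to Proposition~\ref{prop:drift}.
\end{proof}

Let $L=\max\{d(x,sx):s\in\supp\mu\}$, let $y\in Y$, and put $R_j=b_y(Z_{jp}x)$. The increments of $(R_j)$ have absolute value at most $Lp$. Lemma~\ref{lem:uniform}, applied to the point $Z_{jp}^{-1}y$, shows that the conditional expectation of $R_{j+1}-R_j$ given $s_1,\dots,s_{jp}$ is at least $2\lambda p$. By the Azuma--Hoeffding inequality,
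\[
\PP\big(R_j\leq\tfrac32\lambda pj\big)\leq e^{-c'j},
\]
where $c'>0$ depends only on $\lambda$ and $L$.

Now let $j=\lfloor n/p\rfloor$. If $b_y(Z_nx)\leq\lambda n$, then $R_j\leq\lambda n+Lp$, and this is at most $\frac32\lambda pj$ once $n$ exceeds a bound independent of $y$. Choosing $C$ large enough to cover the remaining values of $n$, we obtain~\eqref{eq:escape}. \qed

\subsection{Random ping-pong sets}\label{sec:pingpong}

\begin{prop}\label{prop:pingpong}
Suppose that $G$ acts on a $\CAT(0)$ space $Y$ of bounded geometry and that~\eqref{eq:escape} holds. Let $a_1,\dots,a_m$ be independent copies of $Z_n$, where $m=\lceil e^{cn/4}\rceil$, and put $A=\{a_1^{\pm1},\dots,a_m^{\pm1}\}$. There is a constant $K$ such that, with probability tending to $1$ as $n\to\infty$:
\begin{enumerate}
\item the $a_i$ are distinct and nontrivial;
\item for every $y\in Y$, all but at most $K$ elements $a\in A$ satisfy $d(y,ax)\geq d(y,x)+\lambda n/2$.
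\end{enumerate}
In this case $A$ plays ping-pong with multiplicity $K$, for the function $h(g)=d(x,gx)$.
\end{prop}

\begin{proof}
Taking $y=gx$ in~\eqref{eq:escape} shows that $\PP(Z_n=g)\leq Ce^{-cn}$ for each $g\in G$. So (1) fails with probability at most $Cm^2e^{-cn}$, which tends to $0$.

For (2), we first reduce to exponentially many points $y$. Let $L$ be as above and put $R=2L^2/\lambda$. Suppose $d(x,y)>Rn$, and let $y'$ be the point of $[x,y]$ at distance $Rn$ from $x$. Let $d(x,z)\leq Ln$. Place a comparison triangle for $x,y,z$ in the plane with $\bar x$ at the origin and $\bar y$ on the positive first axis, and let $u$ be the first coordinate of $\bar z$. Then $d(y,z)\geq d(y,x)-u$, while
\[
d(y',z)\leq\sqrt{(Rn)^2-2Rnu+(Ln)^2}\leq Rn-u+\frac{L^2n}{2R}.
\]
Thus $b_y(z)\geq b_{y'}(z)-\lambda n/4$.

Since $Y$ is geodesic and each ball of radius $2$ is covered by boundedly many balls of radius $1$, there is a constant $B$ such that the ball of radius $Rn$ about $x$ is covered by at most $e^{Bn}$ balls of radius $1$. Let $\mathcal N$ be the set of their centres. For each $y\in Y$ there is then a point $y''\in\mathcal N$ with
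\begin{equation}\label{eq:net}
b_y(ax)\geq b_{y''}(ax)-\lambda n/4-2\qquad\text{for all $a\in A$.}
\end{equation}

Call an index $i$ \emph{bad} for $y''$ if $b_{y''}(a_ix)\leq\lambda n$ or $b_{y''}(a_i^{-1}x)\leq\lambda n$. For fixed $y''$ these events are independent, and by~\eqref{eq:escape} and symmetry each has probability at most $2Ce^{-cn}$. Fix an integer $r>2B/c$. For large $n$, the probability that some point of $\mathcal N$ has at least $r$ bad indices is at most
\[
e^{Bn}\,\big(2Cm\,e^{-cn}\big)^r\leq e^{Bn-rcn/2},
\]
which tends to $0$. Together with~\eqref{eq:net}, this proves (2) with $K=2r$.

The final statement holds because $h(ga)-h(g)=d(y,ax)-d(y,x)$ for $y=g^{-1}x$.
\end{proof}

\subsection{End of proof of Theorem~\ref{thm:main}}\label{sec:end}

Let $G$ act properly on a complete $\CAT(0)$ space $X$ of bounded geometry. Note that such a space is proper. We first remove fixed points at infinity.

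\begin{lemma}\label{lem:infinity}
There are a homomorphism $\chi:G\to\R^j$, for some $j\geq 0$, and an isometric action of $G$ on a complete $\CAT(0)$ space $X'$ of bounded geometry, such that:
\begin{enumerate}
\item $G$ fixes no point of $\partial X'$;
\item if a finite subset of $\ker\chi$ moves some point of $X'$ by less than $\eta$, then it moves some point of $X$ by less than $\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $X_0=X$. Suppose that $G$ fixes the endpoint of a ray $r$ in $X_i$. Each element of $G$ has bounded displacement along $r$, so $G$ acts on an ultralimit $W$ of the pointed spaces $(X_i,r(n))$. This is a complete $\CAT(0)$ space of bounded geometry. The ray $r$ gives an oriented line in $W$, and all its $G$-translates are parallel to it, with the same orientation. The union of all lines parallel to it is a closed convex set which splits as $\R\times X_{i+1}$ \cite[Theorem II.2.14]{BH}. The group $G$ preserves this splitting, and acts on $\R$ by translations through a homomorphism $\chi_i$.

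If a finite subset of $\ker\chi_i$ moves a point of $X_{i+1}$ by less than $\eta$, then it does so in $W$. By the definition of the ultralimit, it also does so in $X_i$.

If the construction can be carried out $j$ times, then $\R^j\times X_j$ embeds isometrically in an iterated ultralimit of $X$. Approximating an orthonormal basis of $\R^j$, we find $j$ points of $X$ which are $1$-separated and lie in a ball of radius $2$. By bounded geometry the process therefore stops at some $X_j$. Take $X'=X_j$ and $\chi=(\chi_0,\dots,\chi_{j-1})$.
\end{proof}

Suppose first that $G$ preserves no flat in $X'$. Then Theorem~\ref{thm:escape} applies to $X'$. The resulting space $Y$ embeds isometrically in $X'$, so it has bounded geometry, and Proposition~\ref{prop:pingpong} gives the second alternative of Theorem~\ref{thm:main}.

Suppose now that $G$ preserves a flat $E\subset X'$, and let $H$ be the kernel of the induced homomorphism $G\to\R^j\times\Isom(E)$. By Lemma~\ref{lem:infinity}(2), each finite subset of $H$ moves suitable points of $X$ by arbitrarily small amounts. We apply the Margulis lemma of Breuillard, Green and Tao~\cite[Corollary 11.17]{BGT}. It states that if each ball of radius $4$ in a metric space is covered by at most $P$ balls of radius $1$, then there is $\eta=\eta(P)>0$ such that, in any group of isometries acting properly, the elements moving a given point by less than $\eta$ generate a virtually nilpotent subgroup. Since the action on $X$ has finite kernel, it follows that every finitely generated subgroup of $H$ is elementary amenable, and hence so is $H$.

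The group $G/H$ is finitely generated and linear. If it is virtually solvable, then $G$ is elementary amenable. Otherwise, by~\cite{Tits}, $G/H$ and hence $G$ contains a free group with basis $\{u,v\}$. Consider the elements $wuw^{-1}$, where $w$ runs over the $2^{i-1}$ positive words of length $i$ in $u,v$ which end in $v$. They form a basis of a free subgroup, because the rooted tree of prefixes of these words, with a $u$-loop attached at each leaf, is a folded graph. Their word lengths are at most linear in $i$, so the second alternative holds with $K=1$. \qed

\begin{proof}[Proof of Corollary~\ref{cor:dixmier}]
Let $G$ be unitarisable. This property passes to subgroups~\cite{Pisier}, and amenability can be checked on finitely generated subgroups, so we may assume that $G$ is finitely generated. By a theorem of Bo\.zejko and Fendler~\cite{BF} (see also~\cite[Chapter 2]{Pisier}), there is a constant $C_G$ with the following property. Whenever $f:G\to\mathbb C$ satisfies $f(g^{-1}g')=f_1(g,g')+f_2(g,g')$ for all $g,g'$, we have
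\[
\|f\|_{\ell^2}\leq C_G\Big(\sup_g\sum_{g'}|f_1(g,g')|+\sup_{g'}\sum_g|f_2(g,g')|\Big).
\]
Suppose $A$ plays ping-pong with multiplicity $K$ for the function $h$, and let $f$ be the indicator function of $A$. Let $f_1(g,g')$ be the part of $f(g^{-1}g')$ on which $h(g')\leq h(g)$, and let $f_2$ be the rest. Both suprema are at most $K$, so $|A|\leq(2C_GK)^2$. This rules out the second alternative of Theorem~\ref{thm:main}, and so $G$ is amenable. The converse holds for all groups.
\end{proof}

\end{document}
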